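\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hf}{Hilb}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Char}{char}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{mquestion}[theorem]{Main Question}

\title{The Fr\"oberg Conjecture Below Twice the Initial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fr\"oberg's conjecture predicts the Hilbert function of an ideal of $K[x_1,\ldots,x_n]$ generated by $r$ general forms of degrees $d_1\le\cdots\le d_r$. We prove it in every degree $t<2d_1$, for all $n$, $r$ and $d_1,\ldots,d_r$, when the characteristic of $K$ is zero or greater than $t$. For forms of a single degree $d$, this is the entire range before the first Koszul relation. For arbitrary $n$ and $r$, the conjecture was previously known only through degree $d+2$.
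\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an infinite field and give $R=K[x_1,\ldots,x_n]$ its usual grading. We put $N_j=\dim_K R_j$, so that $N_j=0$ for $j<0$, and we write $\Hf_{R/I}(t)=N_t-\dim_K I_t$ for a homogeneous ideal $I$. Once the degrees of the generators of $I$ are fixed, there are two extremal problems: how slowly can $I$ grow, and how fast?

Macaulay \cite{Ma} found the slowest growth, and Eisenbud, Green and Harris \cite{EGH} conjectured how his bound improves when $I$ contains a regular sequence of given degrees. G\"unt\"urk\"un and Hochster \cite{GH} established the predicted lower bound on $\dim_K I_3$ for $n+2$ quadrics containing a regular sequence of length $n$, and they settled the quadratic case in five variables. A proof of the whole conjecture in characteristic zero has recently been given in the preprint \cite{OAI}.

The fastest growth is attained by general forms. Its expected value was written down by Fr\"oberg in 1985.

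\begin{conjecture}[Fr\"oberg \cite{Fr}]\label{conj}
If $I\subseteq R$ is generated by general forms of degrees $d_1\le\cdots\le d_r$, then
\[
\sum_{t\ge0}\Hf_{R/I}(t)\,z^t=\left[\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^n}\right],
\]
where the brackets delete the first term with a non-positive coefficient and all later terms.
\end{conjecture}

The conjecture is elementary for $r\le n$. It was proved for $n=2$ by Fr\"oberg \cite{Fr} and for $n=3$ by Anick \cite{An}. For $r=n+1$ in characteristic zero it follows from a theorem of Stanley \cite{St}.

For unrestricted $n$ and $r$, progress has come one degree at a time. Suppose that all the forms have degree $d$. Hochster and Laksov \cite{HL} proved the conjecture in degree $d+1$ in 1987. Aubry \cite{Au}, Migliore and Mir\'o-Roig \cite{MM}, and Nenashev \cite{Ne} reached higher degrees under numerical conditions, and Blomenhofer and Casarotti \cite{BC} gave criteria of this kind for unequal degrees. In 2026, Boij, Dannetun and Lundqvist \cite{BDL} proved the conjecture in degree $d+2$ for $d>2$. They also proved it through degree $2d-1$ when $n$ is sufficiently large in terms of $d$. Their argument in degree $d+k$ requires $N_{d+k}\ge N_k^2$.

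In this paper we settle all degrees below $2d_1$, with no condition on $n$, $r$ or the $d_i$. Theorem~\ref{thm-main} states that general forms satisfy
\[
\Hf_{R/I}(t)=\max\Big\{0,\ N_t-\sum_{i=1}^rN_{t-d_i}\Big\}\qquad\text{for } t<2d_1,
\]
provided that $\Char K=0$ or $\Char K>t$. Consequently, in characteristic zero, Conjecture~\ref{conj} holds in full whenever the predicted series vanishes in degree $2d_1-1$. We do not prove the remaining cases in degrees $t\ge 2d_1$.

Like Hochster and Laksov, we bound the dimension of an incidence variety. Theirs parametrizes syzygies of the forms, while ours parametrizes linear functionals that vanish on $I_t$. In \S2 we collect the standard facts that we need. In \S3 we prove a lower bound for the dimension of the product of two arbitrary spaces of forms (Theorem~\ref{thm-product}). In \S4 we apply it to the tangent spaces of catalecticant varieties and obtain a bound on their dimension that is linear in the rank (Theorem~\ref{thm-cat}). In \S5 we deduce the main theorem.

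\section{Background and Preliminaries}

Hilbert functions are unchanged by field extension, and a nonempty open subset of affine space has points over every infinite subfield. We therefore assume that $K$ is algebraically closed.

\begin{notation}
Let $S=K[y_0,\ldots,y_m]$ and $s_j=\dim_KS_j=\binom{j+m}{m}$. The \emph{density} of a subspace $U\subseteq S_j$ is $\dens U=(\dim_KU)/s_j$. The density of a set $X$ of monomials of degree $j$ is $\dens X=|X|/s_j$. For subspaces, $UV$ is the span of all products $uv$. For sets of monomials, $XY$ is the set of all products.
\end{notation}

\begin{lemma}\label{lem-growth}
If $Y$ is a set of monomials of degree $j$ and $Y^+=\{y_0,\ldots,y_m\}Y$, then $(j+1)|Y^+|\ge(j+m+1)|Y|$. Equivalently, $\dens Y^+\ge\dens Y$.
\end{lemma}

\begin{proof}
For $u\in Y$, give the pair $(u,y_i)$ a weight equal to the exponent of $y_i$ in $uy_i$. The pairs with a given $u$ have total weight $j+m+1$. The pairs with a given product have total weight at most $j+1$.
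\end{proof}

\begin{definition}
A set $X$ of monomials of the same degree is \emph{strongly stable} if $uy_j\in X$ and $i<j$ imply $uy_i\in X$. For a subspace $U\subseteq S_k$, we let $\ini(U)$ be the set of initial monomials of its nonzero elements in the reverse lexicographic order with $y_0>\cdots>y_m$. It has $\dim_KU$ elements.
\end{definition}

\begin{theorem}[Galligo, Bayer--Stillman; see {\cite[\S15.9]{Ei}}]\label{thm-gin}
Let $U\subseteq S_k$ be a subspace, and suppose that $\Char K=0$ or $\Char K>k$. Then $\ini(gU)$ is strongly stable for all $g$ in a dense open subset of $\mathrm{GL}_{m+1}(K)$.
\end{theorem}

The \emph{Johnson graph} has as vertices the $k$-element subsets of $\{1,\ldots,\nu\}$, where $0<k<\nu$. Two subsets are adjacent if they share $k-1$ elements. The eigenvalues of its Laplacian are $j(\nu+1-j)$ for $0\le j\le\min\{k,\nu-k\}$, and $0$ is a simple eigenvalue \cite[Theorem 9.1.2]{BCN}. The least positive eigenvalue is therefore $\nu$. Applying this to an indicator function gives the following standard estimate.

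\begin{lemma}\label{lem-johnson}
If a set contains a fraction $x$ of the vertices of the Johnson graph, then at least $\nu\binom{\nu}{k}x(1-x)$ edges join it to its complement.
\end{lemma}

\begin{definition}
Let $\lambda\in R_t^*$ be a linear functional and let $0\le k\le t$. The \emph{catalecticant rank} $\rk_k\lambda$ is the rank of the bilinear form $(u,v)\mapsto\lambda(uv)$ on $R_k\times R_{t-k}$.
\end{definition}

The next lemma is the usual computation of tangent spaces to rank loci. For catalecticants it is used systematically by Iarrobino and Kanev \cite{IK}.

\begin{lemma}\label{lem-tangent}
Let $\Phi_\tau$ be a bilinear form depending linearly on a vector $\tau$, and let $\Sigma$ be a subvariety of the space of these vectors. Suppose that the rank of $\Phi_\tau$ on $\Sigma$ is largest at $\tau=\lambda$. If $u$ and $v$ lie in the left and right kernels of $\Phi_\lambda$, then $\Phi_\tau(u,v)=0$ for every $\tau$ in the tangent space $T_\lambda\Sigma$.
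\end{lemma}

\begin{proof}
Let $\rho$ be the rank of $\Phi_\lambda$. Choose $u_1,\ldots,u_\rho$ and $v_1,\ldots,v_\rho$ so that $(\Phi_\lambda(u_i,v_j))$ is the identity matrix, and put $u_0=u$, $v_0=v$. The function $\tau\mapsto\det(\Phi_\tau(u_i,v_j))_{0\le i,j\le\rho}$ vanishes on $\Sigma$. Its differential at $\lambda$ is $\tau\mapsto\Phi_\tau(u,v)$.
\end{proof}

\section{Products of spaces of forms}

In this section we bound $\dens(UV)$ from below in terms of $\dens U$ and $\dens V$. The bound is a discrete relative of the Brunn--Minkowski inequality. For our application it must be an equality when both densities are $1$, and it must hold however the degrees compare with the number of variables.

\begin{notation}
For integers $\nu\ge2$ and $e\ge0$, and for $0\le x\le1$, put
\[
H_{\nu,e}(x)=\frac{x(\nu+e)}{\nu+ex},\qquad F_{\nu,e}(x)=\frac{x(\nu-1+x+e)}{\nu-1+x+ex}.
\]
The function $H_{\nu,e}$ is increasing. Since $(z+e)/(z+ex)$ is non-increasing in $z>0$, we have $F_{\nu,e}\ge H_{\nu,e}$. Only $H$ is used in \S4, but the induction below needs the stronger bound $F$.
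\end{notation}

\begin{definition}
For a set $X$ of monomials of degree $k$, let $\mu_e(X)$ be the minimum of $|XY|/|Y|$ over all nonempty sets $Y$ of monomials of degree $e$.
\end{definition}

In additive combinatorics such a minimum is called a magnification ratio. Multiplying $Y$ by a variable shows that $\mu_e(X)\le\mu_{e-1}(X)$.

If a variable $y$ does not occur in $X$, then $\mu_e(X)$ is the same whether or not $y$ is allowed in $Y$. Indeed, write $Y=\bigsqcup_j y^jY_j$ with $Y_j$ free of $y$. Then $|XY|=\sum_j|XY_j|$, and each $Y_j$ has degree at most $e$.

\begin{lemma}\label{lem-recursion}
Let $k,m,e\ge1$, let $X$ be a nonempty set of monomials of degree $k$, and let $y$ be a variable. Put
\[
X'=\{u: uy\in X\},\qquad X''=\{u\in X: y\nmid u\}.
\]
If $0\le c'\le\mu_e(X')$, $0\le c''\le\mu_e(X'')$ and $0<c\le\mu_{e-1}(X)$, then
\[
\mu_e(X)\ge c'+c''-\frac{c'c''}{c}.
\]
\end{lemma}

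\begin{proof}
First take $c'=\mu_e(X')$, $c''=\mu_e(X'')$ and $c=\mu_{e-1}(X)$. Since $yX'$ and $X''$ are contained in $X$, we have $c',c''\le\mu_e(X)\le c$.

Let $Y$ have degree $e$, and define $Y'$ and $Y''$ in the same way. The set $XY$ contains $X''Y''$, whose elements are free of $y$. It also contains $yX'Y$ and $yXY'$. Hence
\begin{align*}
|XY|&\ge c''|Y''|+\max\{c'|Y|,\ c|Y'|\}\\
&\ge c''|Y''|+\Big(1-\frac{c''}{c}\Big)c'|Y|+\frac{c''}{c}\,c|Y'|
=\Big(c'+c''-\frac{c'c''}{c}\Big)|Y|.
\end{align*}
The last coefficient is non-decreasing in each of $c',c''\in[0,c]$, so we may decrease $c'$ and $c''$. After that we may decrease $c$.
\end{proof}

We will take $y$ to be the first or the last variable. For a strongly stable set, these choices split $X$ unevenly by a definite amount.

\begin{lemma}\label{lem-bias}
Let $k,m\ge1$ and $\nu=k+m$. Let $X$ be strongly stable of degree $k$ and density $x$. Let $x^+$ and $x^-$ be the densities of $\{u:uy_0\in X\}$ and $\{u:uy_m\in X\}$. Then
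\[
\min\{k(x^+-x),\ k(x-x^-)\}\ge\frac{\nu}{\nu-1}\,x(1-x).
\]
\end{lemma}

\begin{proof}
Identify $y_{j_1}\cdots y_{j_k}$, where $j_1\le\cdots\le j_k$, with the subset $\{j_1+1,\ldots,j_k+k\}$ of $\{1,\ldots,\nu\}$. Divisibility by $y_0$ means that the subset contains $1$, and divisibility by $y_m$ means that it contains $\nu$. By strong stability, a member of $X$ stays in $X$ when one of its elements is replaced by a smaller number not already in it.

Let $C=\binom{\nu}{k}$, let $n_i$ be the number of members of $X$ containing $i$, and put $g_i=\nu n_i/C-kx$. Then
\[
\sum_i g_i=0,\qquad g_1=k(x^+-x),\qquad g_\nu=k(x^--x).
\]
For $i<j$, exactly $n_i-n_j$ edges of the Johnson graph leave $X$ by exchanging $i$ and $j$. Thus $g_1\ge\cdots\ge g_\nu$, and Lemma~\ref{lem-johnson} gives
\[
\nu^2x(1-x)\le\sum_{i<j}(g_i-g_j)=\sum_i(\nu+1-2i)g_i.
\]
The last sum equals $\sum_i(2i-\nu-1)(g_1-g_i)$, which is at most $(\nu-1)\nu g_1$. It also equals $\sum_i(\nu+1-2i)(g_i-g_\nu)$, which is at most $-(\nu-1)\nu g_\nu$.
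\end{proof}

The numerical part of the induction step is the following.

\begin{lemma}\label{lem-numerical}
Let $a\ge b\ge2$ and $e\ge1$ be integers, and let $\nu=a+b$. Let $0\le x_1\le x\le x_0\le1$, with $x>0$ and $a(x_0-x)=b(x-x_1)$. Put $p=1-x$ and $v=(x-x_1)/x$, and assume that
\begin{equation}\label{eq-v}
\nu v\ge2p\qquad\text{and}\qquad(\nu-2)v\ge p(1+v).
\end{equation}
Set $A=F_{\nu-1,e}(x_0)$, $B=F_{\nu,e-1}(x)$ and $C=F_{\nu-1,e}(x_1)$. Then
\[
\Delta:=(e+a)A+(e+b)C-\frac{eAC}{B}-(e+\nu)F_{\nu,e}(x)\ \ge\ 0.
\]
\end{lemma}

\begin{proof}
Put $\alpha=x_0-x$ and $\beta=x-x_1$, so that $a\alpha=b\beta$ and $0\le\alpha\le\beta=vx$. We use the abbreviations
\[
J=\nu-2,\quad M=J+e+x,\quad L=M+p,
\]
\[
D=J+(e+1)x,\quad D_i=J+(e+1)x_i,\quad E=\frac{J}{DD_0D_1}.
\]
Then $M=D+ep$ and $D+p=L-ep$. Writing $f=F_{\nu-1,e}(x)$, we have
\[
f=\frac{xM}{D},\qquad B=\frac{xM}{D+p},\qquad F_{\nu,e}(x)=\frac{x(M+1)}{D+1},\qquad f-B=\frac{Bp}{D}.
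\]
Direct subtraction gives $A=f+\sigma_0\alpha$ and $C=f-\sigma_1\beta$, where
\[
\sigma_i=\frac{JM+x_iD}{DD_i},\qquad \sigma_1-\sigma_0=eLE(\alpha+\beta).
\]
Since $a\alpha(\alpha+\beta)=\nu\alpha\beta$, it follows that $aA+bC=\nu f-e\nu LE\alpha\beta$. Now
\[
\Delta=aA+bC+eB-(e+\nu)F_{\nu,e}(x)+\frac{e(A-B)(B-C)}{B}.
\]
Substituting $A-B=\sigma_0\alpha+Bp/D$ and $B-C=\sigma_1\beta-Bp/D$, we obtain $\Delta/e=T_0+T_1+T_2$, where
\begin{gather*}
T_0=\frac{\nu f+eB-(e+\nu)F_{\nu,e}(x)}{e}-\frac{Bp^2}{D^2},\\
T_1=\frac pD(\sigma_1\beta-\sigma_0\alpha),\qquad
T_2=\alpha\beta\Big(\frac{\sigma_0\sigma_1}{B}-\nu LE\Big).
\end{gather*}
We estimate these three terms in turn.

Using $M=D+ep$ and $\nu+(e-1)x=D+2p$, the first fraction in $T_0$ becomes
\[
xp\Big(\frac{\nu}{D}+\frac{e-1}{D+p}-\frac{e+\nu}{D+1}\Big)
=\frac{xp^2(D+\nu)}{D(D+p)(D+1)}\ge\frac{xp^2}{D(D+p)}.
\]
Therefore
\begin{equation}\label{eq-T0}
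T_0\ge\frac{xp^2(D-M)}{D^2(D+p)}\ge-\frac{exp^3}{D^3}.
\end{equation}

Next, $\sigma_1\beta-\sigma_0\alpha=\sigma_0(\beta-\alpha)+eLE(\alpha+\beta)\beta$. We have $\sigma_0\ge eJ/(DD_0)$, $L\ge D$ and $(\alpha+\beta)\beta\ge2\alpha\beta$. Hence
\begin{equation}\label{eq-T1}
T_1\ge\frac{eJp(\beta-\alpha)}{D^2D_0}+2epE\alpha\beta.
\end{equation}

To estimate $T_2$, discard the term $x_0x_1D^2$ in the numerator of $\sigma_0\sigma_1$, and note that $M(D+p)/D\ge L$. This gives
\begin{align*}
\frac{\sigma_0\sigma_1}{B}&\ge\frac Ex\big(JL+(x_0+x_1)(L-ep)\big)\\
&\ge\frac Ex\big(JL+2x(L-ep)-(\beta-\alpha)L\big),
\end{align*}
because $x_0+x_1=2x-(\beta-\alpha)$. As $\nu=J+2$, we get
\[
T_2+2epE\alpha\beta\ge\frac{EL\alpha\beta}{x}\big(Jp-(\beta-\alpha)\big).
\]
Since $\alpha\le p$, $a\le J$ and $b\ge2$, we have $\beta-\alpha=(a/b-1)\alpha\le(J/2-1)p$. So $Jp-(\beta-\alpha)\ge\nu p/2$. By the first inequality in \eqref{eq-v}, together with $L\ge e$ and $D_1\le D$,
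\begin{equation}\label{eq-T2}
T_2+2epE\alpha\beta\ge EL\alpha p\,\frac{\nu v}{2}\ge\frac{eJp^2\alpha}{D^2D_0}.
\end{equation}

Finally we add \eqref{eq-T1} and \eqref{eq-T2}. Using $p\le1$, then $D_0\le(1+v)D$, and then the second inequality in \eqref{eq-v}, we find
\[
T_1+T_2\ge\frac{eJp^2\beta}{D^2D_0}\ge\frac{exp^2}{D^3}\cdot\frac{Jv}{1+v}\ge\frac{exp^3}{D^3}.
\]
With \eqref{eq-T0}, this proves that $\Delta\ge0$.
\end{proof}

\begin{proposition}\label{prop-monomial}
Let $k,m\ge1$ and $e\ge0$. If $X$ is strongly stable of degree $k$ and density $x$, then
\[
\mu_e(X)\ge\gamma(k,m,e)\,F_{k+m,e}(x),\quad\text{where}\quad
\gamma(k,m,e)=\frac{s_{k+e}}{s_e}=\frac{(e+k+m)!\,e!}{(e+k)!\,(e+m)!}.
\]
\end{proposition}

\begin{proof}
Put $\nu=k+m$ and $p=1-x$. We use induction on $\nu+e$. If $X$ is empty or $e=0$, both sides equal $|X|$. So let $x>0$ and $e\ge1$.

\medskip\noindent\textit{Case 1.} Suppose that $k=1$ or $m=1$. Then $|X|=\nu x$ and $\gamma(k,m,e)=(e+\nu)/(e+1)$. We claim that $\mu_e(X)\ge(e+|X|)/(e+1)$. For $k=1$, this is Lemma~\ref{lem-growth} in the variables that make up $X$. For $m=1$, it follows from $|XY|\ge|X|+|Y|-1$ and $|Y|\le e+1$.

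It remains to see that $F_{\nu,e}(x)\le(e+\nu x)/(e+\nu)$. This holds because $\nu+e\le\nu(e+1)$, and so
\[
1-F_{\nu,e}(x)=\frac{p(\nu-p)}{\nu+e-(e+1)p}\ge\frac{p\nu}{\nu+e}.
\]

\medskip\noindent\textit{Case 2.} Suppose that $k,m\ge2$. Put $a=\max\{k,m\}$ and $b=\min\{k,m\}$. We form $X'$ and $X''$ as in Lemma~\ref{lem-recursion}, with $y=y_0$ if $k\ge m$ and $y=y_m$ if $k<m$. We regard $X''$ as a set of monomials in the $m$ variables other than $y$. Both sets are strongly stable, and
\[
k\dens X'+m\dens X''=\nu x.
\]
Let $(x_0,x_1)=(\dens X',\dens X'')$ if $k\ge m$, and $(x_0,x_1)=(\dens X'',\dens X')$ if $k<m$. In both situations Lemma~\ref{lem-bias} gives
\[
a(x_0-x)=b(x-x_1)\ge\frac{\nu}{\nu-1}\,xp.
\]
As $b\le\nu/2$, the number $v=(x-x_1)/x$ satisfies $v\ge2p/(\nu-1)$.

This gives the first inequality in \eqref{eq-v}. It also gives the second whenever $2(\nu-2-p)\ge\nu-1$, and so whenever $\nu\ge5$ or $p\le1/2$. The only other possibility is $k=m=2$ and $x\in\{1/6,1/3\}$. Then $x_1$ is a multiple of $1/3$ that is less than $x$. Hence $x_1=0$ and $v=1$, and the second inequality holds again.

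The numbers $\gamma(k-1,m,e)$, $\gamma(k,m-1,e)$ and $\gamma(k,m,e-1)$ are obtained from $\gamma(k,m,e)$ by multiplying by
\[
\frac{e+k}{e+\nu},\qquad\frac{e+m}{e+\nu},\qquad\frac{(e+k)(e+m)}{e(e+\nu)},
\]
respectively. We apply Lemma~\ref{lem-recursion} with the three lower bounds supplied by the induction hypothesis. In the notation of Lemma~\ref{lem-numerical}, the result is
\[
\mu_e(X)\ge\frac{\gamma(k,m,e)}{e+\nu}\Big((e+a)A+(e+b)C-\frac{eAC}{B}\Big).
\]
By that lemma, the right side is at least $\gamma(k,m,e)F_{\nu,e}(x)$.
\end{proof}

\begin{theorem}\label{thm-product}
Let $k,m\ge1$, and suppose that $\Char K=0$ or $\Char K>k$. For all subspaces $U\subseteq S_k$ and $V\subseteq S_e$,
\[
\dens(UV)\ge H_{k+m,e}(\dens U)\cdot\dens V.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm-gin} we may choose coordinates in which $X=\ini(U)$ is strongly stable. Let $Y=\ini(V)$. Then $XY\subseteq\ini(UV)$, so $\dim_KUV\ge\mu_e(X)|Y|$. Now apply Proposition~\ref{prop-monomial} and the inequality $F\ge H$.
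\end{proof}

\section{Functionals of bounded catalecticant rank}

The space $R_t^*$ has dimension $N_t$, and $\rk_k\lambda$ is at most $N_k$. In this section we compare the two quantities on the loci where the rank drops.

\begin{mquestion}\label{question}
Let $2k<t$. Does the set of $\lambda\in R_t^*$ with $\rk_k\lambda\le\rho$ have dimension at most $\rho N_t/N_k$?
\end{mquestion}

Theorem~\ref{thm-cat} shows that it does. We will filter a conormal space by the powers of a general linear form and estimate the graded pieces two at a time. The next lemma is the estimate for one such pair.

\begin{lemma}\label{lem-pair}
Let $i,m\ge0$, and suppose that $\Char K=0$ or $\Char K>i$. Let $U,U_1\subseteq S_i$ and $V\subseteq S_{i+1}$ be subspaces. Suppose that there are integers $c$ and $q\ge0$ with
\[
\dim_KU\ge c,\qquad\dim_KU_1=c+q,\qquad\dim_KV=s_{i+1}-q.
\]
Then
\[
s_i\dens(U_1U_1)+s_{i+1}\dens(UV)\ge(s_i+s_{i+1})\,\frac{c}{s_i}.
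\]
\end{lemma}

\begin{proof}
There is nothing to prove if $c\le0$. If $c=s_i$, then $q=0$ and all the spaces have density $1$. So assume that $0<c<s_i$, which forces $i,m\ge1$. Put
\[
\nu=i+m,\quad x=\frac{c}{s_i},\quad h=H_{\nu,i+1}(x),\quad G(z)=zH_{\nu,i}(z)=\frac{(\nu+i)z^2}{\nu+iz}.
\]
By Theorem~\ref{thm-product}, the left side of the desired inequality is at least
\begin{equation}\label{eq-pair}
s_i\,G(x+q/s_i)+(s_{i+1}-q)h.
\end{equation}
The function $G$ is convex, and
\[
G'(x)=\frac{x(\nu+i)}{\nu+ix}\Big(1+\frac{\nu}{\nu+ix}\Big)\ge\frac{x(2\nu+i)}{\nu+ix}\ge h.
\]
So \eqref{eq-pair} is at least $s_iG(x)+s_{i+1}h$, and it suffices to show that $s_{i+1}(h-x)\ge s_i(x-G(x))$. We have
\[
\frac{s_{i+1}}{s_i}=\frac{\nu+1}{i+1},\qquad h-x=\frac{(i+1)x(1-x)}{\nu+(i+1)x},\qquad x-G(x)=\frac{\nu x(1-x)}{\nu+ix}.
\]
The required inequality is thus $(\nu+1)(\nu+ix)\ge\nu(\nu+(i+1)x)$. It reduces to $\nu+ix\ge\nu x$, which is true.
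\end{proof}

We can now answer Main Question~\ref{question}.

\begin{theorem}\label{thm-cat}
Let $0\le2k<t$, and suppose that $\Char K=0$ or $\Char K>t$. Then for every $\rho\ge0$,
\[
\dim\{\lambda\in R_t^*:\rk_k\lambda\le\rho\}\le\rho\,\frac{N_t}{N_k}.
\]
\end{theorem}

\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. We take $S=K[x_1,\ldots,x_{n-1}]$, so that $m=n-2$. Setting $x_n=1$ identifies $R_j$ with the space $S_{\le j}$ of polynomials of degree at most $j$. For $a+b\le t$, a functional $\lambda\in R_t^*$ then defines a bilinear form $(u,v)\mapsto\lambda(uv)$ on $S_{\le a}\times S_{\le b}$. We denote its rank by $r(a,b)$ and put $r(-1,b)=0$. Note that $r(a,b)=r(b,a)$, that $r$ is non-decreasing in each argument, and that $r(k,t-k)=\rk_k\lambda$.

\medskip\noindent\textit{Step 1: the choice of a point.} Let $\Sigma$ be an irreducible component of the closed set in the statement. That set is stable under the connected group $\mathrm{GL}_n(K)$, and hence so is $\Sigma$. Let $\Sigma^\circ$ be the dense open set of smooth points of $\Sigma$ at which every $r(a,b)$ takes its largest value on $\Sigma$. For $\lambda\in\Sigma^\circ$, let $W\subseteq R_t$ be the annihilator of $T_\lambda\Sigma$. Then
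\begin{equation}\label{eq-W}
\dim_KW=N_t-\dim\Sigma.
\end{equation}
Replacing $\lambda$ by $g\lambda$ replaces $W$ by $gW$. The set of $g$ with $g\lambda\in\Sigma^\circ$ is open and nonempty. By Theorem~\ref{thm-gin}, we may therefore fix $\lambda\in\Sigma^\circ$ such that $\ini(W)$ is strongly stable for $x_1>\cdots>x_n$.

For $0\le l\le t$, let $W_l\subseteq S_l$ be the space of degree $l$ components of the elements of $W\cap S_{\le l}$, and put $\zeta_l=\dens W_l$. Then $\dim_KW=\sum_ls_l\zeta_l$. Because the order is reverse lexicographic, a monomial $u\in S_l$ lies in $\ini(W_l)$ exactly when $ux_n^{t-l}\in\ini(W)$. For $l<t$, strong stability gives $\{x_1,\ldots,x_{n-1}\}\ini(W_l)\subseteq\ini(W_{l+1})$. By Lemma~\ref{lem-growth},
\begin{equation}\label{eq-monotone}
\zeta_0\le\zeta_1\le\cdots\le\zeta_t.
\end{equation}

\medskip\noindent\textit{Step 2: two consecutive degrees.} For $a+b\le t$, let
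\[
\Ker(a,b)=\{u\in S_{\le a}:\lambda(uS_{\le b})=0\},
\]
and let $U(a,b)\subseteq S_a$ be the space of degree $a$ components of its elements. We have $\dim_K\Ker(a,b)=N_a-r(a,b)$ and $\Ker(a,b)\cap S_{\le a-1}=\Ker(a-1,b)$. Hence
\[
\dim_KU(a,b)=s_a-r(a,b)+r(a-1,b).
\]
By Lemma~\ref{lem-tangent}, $\Ker(a,b)\Ker(b,a)\subseteq W$. Taking components of degree $a+b$, we obtain
\[
U(a,b)\,U(b,a)\subseteq W_{a+b}.
\]

For $0\le i\le k$, put
\[
c_i=s_i-r(i,i+1)+r(i-1,i),\qquad q_i=r(i,i+1)-r(i,i)\ge0.
\]
These are defined because $2k+1\le t$. The dimension formula above gives
\[
\dim_KU(i,i+1)\ge c_i,\quad\dim_KU(i,i)=c_i+q_i,\quad\dim_KU(i+1,i)=s_{i+1}-q_i.
\]
So Lemma~\ref{lem-pair} applies to these three spaces, and it yields
\[
c_i\le w_{2i}\zeta_{2i}+w_{2i+1}\zeta_{2i+1},\quad\text{where}\quad
w_{2i}=\frac{s_i^2}{s_i+s_{i+1}},\quad w_{2i+1}=\frac{s_is_{i+1}}{s_i+s_{i+1}}.
\]
The sum of the $c_i$ telescopes to $N_k-r(k,k+1)$, and $r(k,k+1)\le r(k,t-k)\le\rho$. Putting $w_l=0$ for $l>2k+1$, we conclude that
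\begin{equation}\label{eq-sum}
N_k-\rho\le\sum_{l=0}^tw_l\zeta_l.
\end{equation}

\medskip\noindent\textit{Step 3: comparison of weights.} Let $\Omega_l=w_0+\cdots+w_l$. For $i\le k$ we have $\Omega_{2i+1}=s_0+\cdots+s_i=N_i$. Moreover,
\[
s_i=\frac{n-1}{i+n-1}N_i\qquad\text{and}\qquad\frac{s_{i+1}}{s_i+s_{i+1}}=\frac{i+n-1}{2i+n},
\]
so $\Omega_{2i}=N_i-w_{2i+1}=N_i(2i+1)/(2i+n)$. Therefore
\[
\frac{\Omega_{2i}}{N_{2i}}=\frac{\Omega_{2i+1}}{N_{2i+1}}=\frac{N_i}{N_{2i+1}}=\prod_{j=1}^{n-1}\frac{i+j}{2i+1+j}.
\]
Each factor is non-increasing in $i$, so this ratio is at least $N_k/N_{2k+1}\ge N_k/N_t$. For $l>2k+1$ we have $\Omega_l=N_k$. Thus $\Omega_l/N_k\ge N_l/N_t$ for all $l\le t$, with equality for $l=t$. Summation by parts and \eqref{eq-monotone} now give
\[
\sum_{l=0}^t\Big(\frac{s_l}{N_t}-\frac{w_l}{N_k}\Big)\zeta_l
=\sum_{l=0}^{t-1}\Big(\frac{\Omega_l}{N_k}-\frac{N_l}{N_t}\Big)(\zeta_{l+1}-\zeta_l)\ge0.
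\]
Combining this with \eqref{eq-sum} and \eqref{eq-W}, we get
\[
1-\frac{\rho}{N_k}\le\frac{\dim_KW}{N_t}=1-\frac{\dim\Sigma}{N_t}.\qedhere
\]
\end{proof}

\begin{remark}
The hypothesis $2k<t$ cannot be weakened to $2k\le t$. For $t=2$ and $k=\rho=1$, the locus has dimension $n$, which exceeds $N_2/N_1=(n+1)/2$ when $n\ge2$. This is why our argument stops at degree $2d_1-1$.
\end{remark}

\section{The Fr\"oberg conjecture when $t<2d_1$}

In this section $I=(f_1,\ldots,f_r)\subseteq R$, where $\deg f_i=d_i$ and $1\le d_1\le\cdots\le d_r$. We write
\[
\chi(t)=N_t-\sum_{i=1}^rN_{t-d_i}.
\]
For $t<2d_1$, this is the coefficient of $z^t$ in $\prod_i(1-z^{d_i})/(1-z)^n$.

\begin{theorem}\label{thm-main}
Let $0\le t<2d_1$, and suppose that $\Char K=0$ or $\Char K>t$. If $f_1,\ldots,f_r$ are general, then
\[
\Hf_{R/I}(t)=\max\{0,\chi(t)\},
\]
and this is the value predicted by Conjecture~\ref{conj}.
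\end{theorem}

\begin{proof}
Forms of degree greater than $t$ affect neither side, so we discard them. For the remaining forms, $k_i=t-d_i$ satisfies $0\le2k_i<t$.

Let $P=\prod_iR_{d_i}$, and let $h$ be the least value of $\Hf_{R/I}(t)$ on $P$. It is attained on a dense open set. Since $I_t=\sum_if_iR_{k_i}$, we have $h\ge\max\{0,\chi(t)\}$.

For the reverse inequality, consider the closed set
\[
Z=\{(f,\lambda)\in P\times R_t^*:\lambda(f_iR_{k_i})=0\text{ for all }i\}.
\]
The fiber of $Z$ over any $f\in P$ is the vector space $(R/I)_t^*$. Hence
\begin{equation}\label{eq-Z}
\dim Z\ge\dim P+h.
\end{equation}

Partition $R_t^*$ into finitely many locally closed sets on each of which all the ranks $\rho_i=\rk_{k_i}\lambda$ are constant. Let $\Sigma$ be one of them. For $\lambda\in\Sigma$, the condition $\lambda(f_iR_{k_i})=0$ defines a subspace of codimension $\rho_i$ in $R_{d_i}$. So the part of $Z$ over $\Sigma$ has dimension at most
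\[
\dim P+\dim\Sigma-\sum_i\rho_i.
\]
By Theorem~\ref{thm-cat}, $\rho_i\ge(N_{k_i}/N_t)\dim\Sigma$ for every $i$. Since $0\le\dim\Sigma\le N_t$, it follows that
\[
\dim\Sigma-\sum_i\rho_i\le\frac{\dim\Sigma}{N_t}\,\chi(t)\le\max\{0,\chi(t)\}.
\]
Thus $\dim Z\le\dim P+\max\{0,\chi(t)\}$, and \eqref{eq-Z} gives $h\le\max\{0,\chi(t)\}$.

It remains to compare this value with the truncated series. If $\chi(j)>0$ for all $j\le t$, both equal $\chi(t)$. If $\chi(j)\le0$ for some $j\le t$, the formula in degree $j$ gives $(R/I)_j=0$. Then $(R/I)_t=0$, as predicted.
\end{proof}

For the corollaries we assume that $\Char K=0$. The first extends the theorem of Hochster and Laksov from linear syzygies to all syzygies of degree less than $d$.

\begin{corollary}
Let $f_1,\ldots,f_r$ be general forms of degree $d$, and let $0\le k<d$. Then the map
\[
R_k^{\,r}\longrightarrow R_{d+k},\qquad(u_1,\ldots,u_r)\longmapsto\sum_iu_if_i,
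\]
is injective or surjective. In particular, the largest value of $\dim_KI_{d+k}$ over all ideals generated by $r$ forms of degree $d$ is $\min\{rN_k,N_{d+k}\}$. \qed
\end{corollary}

The bound on $k$ is best possible. For $k=d$ and $r\ge2$ the Koszul relations lie in the kernel, whether or not the map is surjective.

\begin{corollary}
If $\chi(2d_1-1)\le0$, then Conjecture~\ref{conj} holds for $(n;d_1,\ldots,d_r)$ in all degrees. For forms of a single degree $d$, this applies whenever
\[
r\ge\frac{N_{2d-1}}{N_{d-1}}=\prod_{j=1}^{n-1}\frac{2d-1+j}{d-1+j}.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-main}, the actual and the predicted series agree through degree $2d_1-1$ and vanish in that degree. Both therefore vanish in all higher degrees.
\end{proof}

\begin{corollary}
If $f_1,\ldots,f_r$ and the linear form $\ell$ are general, then multiplication by $\ell$ from $(R/I)_{t-1}$ to $(R/I)_t$ has maximal rank for $1\le t<2d_1$.
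\end{corollary}

\begin{proof}
We may assume that $n\ge2$ and $(R/I)_t\ne0$. Then the source and the target have dimensions $\chi(t-1)$ and $\chi(t)$. By Theorem~\ref{thm-main} for the polynomial ring $R/(\ell)$, the cokernel has dimension $\max\{0,\chi(t)-\chi(t-1)\}$.
\end{proof}

\end{document}
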